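\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\dd{\,\mathrm d}
\def\E{\mathcal E}
\def\D{\mathcal D}
\def\T{\mathcal T}
\def\ZZ{\mathcal Z}
\def\ba{\mathbf a}
\def\ff{\mathbf f}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Bilinear Fourier restriction by heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Demeter and Gautam that the lacunary polygon is a bilinear Fourier multiplier outside the locally $L^2$ range. It rests on a vector-valued estimate for bilinear Hilbert transforms of varying slopes, which we prove by differentiating an explicit scalar energy. The argument uses no tiles or trees, and no known bound for the bilinear Hilbert transform.
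\end{abstract}

\maketitle

\section{Introduction}

To a set $D\subset\R^2$ one attaches the bilinear Fourier restriction
\[
T_D(f,g)(x)=\int_D\widehat f(\xi)\,\widehat g(\eta)\,e^{2\pi ix(\xi+\eta)}\dd\xi\dd\eta .
\]
The question is whether $T_D$ maps $L^{p_1}\times L^{p_2}$ to $L^{p_3'}$, where $\frac1{p_1}+\frac1{p_2}+\frac1{p_3}=1$. Half-planes lead to the bilinear Hilbert transforms
\[
H_s(f,g)(x)=\mathrm{p.v.}\int f(x+st)\,g(x-t)\,\frac{\mathrm dt}{t},
\]
whose symbols are $\pi i\sgn(s\xi-\eta)$. These were bounded by Lacey and Thiele \cite{LT}. Bounds uniform in $s$ are due to Thiele \cite{T}, Grafakos and Li \cite{GL2,Li2}, and Uraltsev and Warchalski \cite{UW}.

Grafakos and Li \cite{GL} treated the disc in the locally $L^2$ range, where all $p_i\ge2$. There the pieces of the boundary can be estimated one at a time and summed by orthogonality. This is no longer enough when $p_1<2$. Demeter and Gautam \cite{DG} reached that range for the lacunary polygon by pooling the Bessel inequalities of all the edges. Their proof imports the single-tree estimate and the tree selection of Muscalu, Tao and Thiele \cite{MTT}, as well as a paraproduct estimate of Li \cite{Li}. Ciccone \cite{C}, following work of Saari and Thiele \cite{ST}, has since given a simple treatment of the paraproducts that arise for such polygons. For the edges she follows \cite{DG}.

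Our purpose is to replace all of this time-frequency analysis by one differential inequality, Proposition \ref{energy}. We place a Gaussian window at each point of phase space and measure the mass $a$ of the three functions in it, together with a localized product $w$ of the last two. An explicit function of $a$ and $w$ dissipates as the spatial scale grows, and the dissipation dominates the trilinear form. The computation does not degenerate as $|s|\to\infty$, and it can be summed over any family of slopes. The only outside results needed are classical linear inequalities, recalled in Section \ref{notation}.

The closest precedent for the method is OpenAI's $L^3$ estimate for the triangular Hilbert transform \cite{O}. From it we take the plan of dominating a form with three odd Gaussian factors by the dissipation of an energy. That paper uses the matrix energy $\operatorname{tr}(R^*R)^{3/2}$ and builds on telescoping arguments of Kova\v c \cite{K} and Durcik \cite{Du}. We use none of its results; our energy is scalar and allows $p_1$ to approach $1$. The link between the triangular form and uniform bounds appears in \cite{KTZ}. Lemma \ref{identity} is a variant of the monotonicity formula of Bennett, Carbery and Tao \cite{BCT}, and the localization in Section \ref{vv} adapts the Fefferman--Stein argument for the area function \cite{FS2}. For nondegenerate slopes, vector-valued bounds of the kind we prove are known from \cite{BM,CDO}.

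\section{The main theorems}

Throughout, the exponents satisfy
\begin{equation}\label{range}
2<p_2,p_3<\infty,\qquad \frac1{p_1}+\frac1{p_2}+\frac1{p_3}=1 .
\end{equation}
This contains the range $1<p_1<2<p_2,p_3<\infty$ of \cite{DG}. Let $P_{\mathrm{lac}}$ be the convex hull of the points $(\pm\cos\pi2^{-\mu},\pm\sin\pi2^{-\mu})$, $\mu\ge1$. Our first result is \cite[Theorem 2.1]{DG}.

\begin{theorem}\label{polygon}
The operator $T_{P_{\mathrm{lac}}}$ maps $L^{p_1}\times L^{p_2}$ to $L^{p_3'}$ whenever \eqref{range} holds.
\end{theorem}

The second result concerns sums of frequency-localized bilinear Hilbert transforms. Their slopes will be taken from
\[
\Sigma=\{s\in\R:\ |s|\ge\tfrac13,\ |s+1|\ge\tfrac13\}.
\]
For each $i=1,2,3$ let $(I^i_\mu)_{\mu\in\Z}$ be pairwise disjoint bounded intervals. Let $\varphi^i_\mu$ be supported on $I^i_\mu$, with $|\partial^k\varphi^i_\mu|\lesssim|I^i_\mu|^{-k}$ for $k\le2$, and put $\widehat{f^i_\mu}=\varphi^i_\mu\widehat{f^i}$. Write $M_\xi f(x)=e^{-2\pi i\xi x}f(x)$.

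\begin{theorem}\label{sums}
Assume \eqref{range}. For any $s_\mu\in\Sigma$, any real $\xi_\mu,\eta_\mu,\theta_\mu$, and Schwartz functions $f^i$,
\[
\sum_\mu\Big|\int H_{s_\mu}\big(M_{\xi_\mu}f^1_\mu,M_{\eta_\mu}f^2_\mu\big)\,M_{\theta_\mu}f^3_\mu\Big|\lesssim\prod_{i=1}^3\|f^i\|_{p_i}.
\]
\end{theorem}

This contains \cite[Theorem 2.2]{DG}, where in addition $s_\mu=|I^2_\mu|/|I^1_\mu|\ge1$ and $I^3_\mu=-I^1_\mu-I^2_\mu$. In \cite{DG} both theorems are reduced to an estimate for discrete model sums, which we neither use nor reprove. Its place is taken by the following inequality.

\begin{theorem}\label{vector}
Assume \eqref{range}, and let $1\le q<\infty$ and $s_\mu\in\Sigma$. For arbitrary functions $f^i_\mu\in L^2(\R)$ with compactly supported Fourier transforms,
\[
\sum_\mu\Big|\int H_{s_\mu}(f^1_\mu,f^2_\mu)\,f^3_\mu\Big|\lesssim
\|(f^1_\mu)\|_{L^{p_1}(\ell^q)}\,\|(f^2_\mu)\|_{L^{p_2}(\ell^2)}\,\|(f^3_\mu)\|_{L^{p_3}(\ell^2)} .
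\]
\end{theorem}

The case of a single $\mu$ is the uniform bound for $H_s$, $s\in\Sigma$, in the range \eqref{range}. Thus that bound is proved here as well.

\section{Notation}\label{notation}

Implicit constants may depend on the exponents, on the bounds for the $\varphi^i_\mu$, and on two parameters $A,K$ which will be fixed in terms of $q$. They never depend on the slopes or the functions. We denote by $\mathcal M$ the Hardy--Littlewood maximal operator and by $S_I$ the multiplier operator with symbol $\chi_I$. The heat kernel $\gamma_t(z)=(4\pi t)^{-1/2}e^{-z^2/4t}$ satisfies
\begin{equation}\label{heat}
\int\gamma_t(z)e^{i\lambda z}\dd z=e^{-t\lambda^2},\qquad
\int i\gamma_t'(z)e^{i\lambda z}\dd z=\lambda e^{-t\lambda^2}.
\end{equation}

The proof of Theorem \ref{vector} uses only the Plancherel and Hausdorff--Young inequalities. To deduce the other two theorems we use the boundedness of $\mathcal M$ and $S_I$ on $L^p$, $1<p<\infty$, and the following facts.
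\begin{itemize}
\item[(LP)] Let $b\in\{2,4\}$ and $\xi_0\in\R$. Suppose that for all large $\mu$ every point of the interval $I_\mu$ has distance $\approx b^{-\mu}$ from $\xi_0$. Then $\|(S_{I_\mu}f)_{\mu\ge1}\|_{L^p(\ell^2)}\lesssim\|f\|_p$ for $1<p<\infty$. This is the Littlewood--Paley inequality combined with the $\ell^2$-valued M.~Riesz theorem \cite[Chapter IV]{S}.
\item[(RF)] The same bound holds for any pairwise disjoint intervals if $2\le p<\infty$ \cite{R}.
\item[(FS)] $\|(\mathcal Mf_\mu)\|_{L^p(\ell^2)}\lesssim\|(f_\mu)\|_{L^p(\ell^2)}$ for $1<p<\infty$ \cite{FS1}.
\end{itemize}
The last two are needed only for Theorem \ref{sums}.

\section{Gaussian windows}

In this section and the next we fix $s\in\Sigma$, $q\ge4$, and three nonzero functions
\[
f^j(x)=\int e^{iv_j\xi x}\nu_j(\xi)\dd\xi,\qquad \nu_j\in C_c^\infty(\R),\qquad (v_1,v_2,v_3)=(1,s,s+1).
\]
Note that $|v_j|\ge\frac13$ and $\frac14\le|\frac s{s+1}|\le4$. Let $A\ge100$.

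A window has a position $y\in\R$, a frequency $\omega\in\R$ and a time $t>0$; its spatial scale is $\sqrt t$. For integration variables $\xi,\xi'$ we abbreviate
\[
X=\xi-\omega,\quad X'=\xi'-\omega,\quad m=\tfrac12(X+X'),\quad \delta=\xi-\xi',\quad\Delta=s\delta .
\]
For a real polynomial $P$ in these variables, define functions of $(y,\omega,t)$ by
\begin{align*}
a_j[P]&=\iint P\,e^{-tm^2-Atv_j^2\delta^2}\,e^{iyv_j\delta}\,\nu_j(\xi)\overline{\nu_j(\xi')}\dd\xi\dd\xi',\qquad a[P]=\sum_{j=1}^3a_j[P],\\
w[P]&=\iint P\,e^{-tm^2-3t\Delta^2}\,e^{iy(\Delta-\xi')}\,\nu_2(\xi)\overline{\nu_3(\xi')}\dd\xi\dd\xi',\\
F[P]&=\int P\,e^{-tX^2}\,e^{iy\xi}\,\nu_1(\xi)\dd\xi .
\end{align*}
We omit the bracket when $P=1$. All these functions are Schwartz in $(y,\omega)$, locally uniformly in $t$. If $P$ is symmetric in $X,X'$, then $a[P]$ is real.

We first bound the $a_j$ by the local averages $\langle f\rangle_r=(\gamma_{2At}*|f|^r)(y)^{1/r}$.

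\begin{lemma}\label{size}
We have $a>0$ and
\begin{gather}
\sup_\omega a_1+\Big(\sqrt t\int a_1^{q/2}\dd\omega\Big)^{2/q}\lesssim\langle f^1\rangle_{q'}^2,\label{size1}\\
\sup_\omega a_j+\sqrt t\int a_j\dd\omega\lesssim\langle f^j\rangle_2^2\qquad(j=2,3).\label{size2}
\end{gather}
Moreover, the mean frequency $c:=a[m]/a$ satisfies
\begin{equation}\label{mean}
tc^2\le2\log\frac{\sup_\omega a}{a}.
\end{equation}
\end{lemma}

\begin{proof}
Put $A_j=A-1/(4v_j^2)\ge97$ and $t_j=tA/A_j\in[t,2t]$, and let
\[
G_j(\zeta)=\int f^j(y+z)\gamma_{2At}(z)e^{-i\zeta z}\dd z=\int e^{-2At(v_j\xi-\zeta)^2}e^{iyv_j\xi}\nu_j(\xi)\dd\xi .
\]
Expanding $|G_j|^2$ and evaluating a Gaussian integral in $\zeta$, we find
\begin{equation}\label{positive}
a_j=C_j\sqrt t\int e^{-t_j(\omega-\zeta/v_j)^2}|G_j(\zeta)|^2\dd\zeta,\qquad C_j=\Big(\frac{4A+A/(A_jv_j^2)}\pi\Big)^{1/2}\approx1 .
\end{equation}
In particular $a_j>0$. Since $\gamma_{2At}\lesssim t^{-1/2}$, the Hausdorff--Young inequality gives $\sqrt t\,\|G_j\|_r^r\lesssim\langle f^j\rangle_{r'}^r$ for $2\le r<\infty$. The case $r=2$ yields \eqref{size2}. For $j=1$, \eqref{positive} is the convolution of $|G_1|^2$ with a kernel of mass $\approx1$. So \eqref{size1} follows from the case $r=q$ and from $\|G_1\|_\infty\le\langle f^1\rangle_1$.

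By \eqref{positive}, $e^{2t\omega^2}a$ is a positive superposition of log-convex functions of $\omega$, hence is log-convex. As $\partial_\omega\log a=2tc$, this gives
\[
\log a(\omega+h)\ge\log a(\omega)+2tch-2th^2 .
\]
Take $h=c/2$ to obtain \eqref{mean}.
\end{proof}

We now center the frequency variables at $c$, and set
\[
Y=X-c,\qquad Y'=X'-c,\qquad V=a[YY'].
\]
Inside a bracket, $c$ is treated as a constant; we never differentiate a bracket containing it. One should think of $V/a$ as the variance of the frequencies present in the window.

\begin{lemma}\label{brackets}
We have $0\le V\le a[XX']$ and $\sum_j|a_j[Y-Y']|\le2\sqrt{aV}$. Also
\[
|F|\lesssim\sqrt a,\qquad |F[Y]|+\sqrt t\,|F[XY]|\lesssim\sqrt V,
\]
and, for $Q=1$ as well as for $Q=\sqrt t\,\Delta$,
\[
|w[Q]|\lesssim a,\qquad |w[QY]|+|w[QY']|\lesssim\sqrt{aV},\qquad |w[QYY']|\lesssim V .
\]
\end{lemma}

\begin{proof}
For a real polynomial $P$ of one variable, let
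\[
u_j^P(x)=\int P(X)e^{-tX^2/2}e^{iv_j\xi x}\nu_j(\xi)\dd\xi .
\]
Put $B=3-1/(4s^2)\in[\frac34,3]$. From \eqref{heat} and $\frac12(X^2+X'^2)=m^2+\frac14\delta^2$ we obtain
\begin{align*}
a_j[P(X)R(X')]&=\int u_j^P(y+z)\,\overline{u_j^R(y+z)}\,\gamma_{A_jt}(z)\dd z,\\
w[P(X)R(X')]&=\int u_2^P(y+z)\,\overline{u_3^R\big(y+\tfrac s{s+1}z\big)}\,\gamma_{Bt}(z)\dd z,\\
F[P(X)]&=\int u_1^P(y+z)\,e^{-i\omega z}\,\gamma_{t/2}(z)\dd z .
\end{align*}
The first line is an inner product. Together with $V=a[XX']-c^2a$, it gives the first two assertions.

Replacing $\gamma$ by $i\gamma'$ inserts a factor $\Delta$ in the second line and a factor $X$ in the third. We have $\gamma_\tau+\sqrt\tau|\gamma_\tau'|\lesssim\gamma_{2\tau}$. After the Cauchy--Schwarz inequality, and a change of variable in the case of $u_3$, every weight that occurs is therefore bounded by a multiple of some $\gamma_\tau$ with $t\lesssim\tau\le96t$. Such a weight is $\lesssim\gamma_{A_jt}$. The remaining assertions follow on taking $P,R\in\{1,X-c\}$.
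\end{proof}

Our trilinear form will be controlled by the quantities
\[
N_0=\frac Va+\frac{(\partial_ya)^2}{a^2},\qquad N=N_0+\frac{|w[\Delta]|^2}{a^2}.
\]
Its density on phase space is
\[
\T=\sqrt t\,\big(F[X^2]\,w[\Delta]-F[X]\,w[\Delta(X+X')]+F\,w[\Delta XX']\big),
\]
which is trilinear in $f^1,f^2,\overline{f^3}$.

\begin{lemma}\label{form}
We have
\begin{gather}
\Big|\int H_s(f^1,f^2)\overline{f^3}\Big|\lesssim\int_0^\infty\!\!\iint|\T|\sqrt t\dd\omega\dd y\dd t,\label{rep}\\
|\T|\lesssim(1+\sqrt t\,|c|)\,a^{3/2}N .\label{pointwise}
\end{gather}
\end{lemma}

\begin{proof}
Call $\xi_1$ the integration variable in $F$. Then $\T$ is the integral of $\nu_1(\xi_1)\nu_2(\xi)\overline{\nu_3(\xi')}$ against
\begin{equation}\label{cubic}
\sqrt t\,(\xi_1-\xi)(\xi_1-\xi')\Delta\;e^{-t(\xi_1-\omega)^2-tm^2-3t\Delta^2}\,e^{iy(\xi_1+\Delta-\xi')} .
\end{equation}
Integration in $y$ sets $\xi_1=\xi'-\Delta$, and the polynomial becomes $\frac{s+1}s\Delta^3$. Integration in $\omega$ turns the Gaussian into $\sqrt{\pi/2t}\,e^{-\beta t\Delta^2}$, where $\beta=3+\frac12(1+\frac1{2s})^2\in[3,7]$. Finally,
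\[
\int_0^\infty\sqrt t\,\Delta^3e^{-\beta t\Delta^2}\dd t=\Gamma(\tfrac32)\,\beta^{-3/2}\sgn\Delta .
\]
On the plane $\xi_1=\xi'-\Delta$, the symbol of $H_s$ is $\pi i\sgn(s\xi_1-s\xi)=-\pi i\sgn((s+1)\Delta)$. Hence $\int H_s(f^1,f^2)\overline{f^3}$ equals $\int_0^\infty\iint\T\sqrt t\dd\omega\dd y\dd t$ times a constant of modulus $\approx1$. This proves \eqref{rep}.

The polynomial in \eqref{cubic} involves only differences of frequencies. We may therefore replace $X,X'$ by $Y,Y'$ throughout the definition of $\T$. Using $F[Y^2]=F[XY]-cF[Y]$ and Lemma \ref{brackets}, we get
\[
|\T|\lesssim(1+\sqrt t\,|c|)\sqrt V\,|w[\Delta]|+\sqrt a\,V,
\]
which implies \eqref{pointwise}.
\end{proof}

\section{Energy estimates}

Set
\[
\kappa=1+\frac1{2q},\qquad \phi(x)=x^{q/2}(1+x)^{\kappa-q/2},\qquad \psi(x)=\int_0^x\phi(r)\,\frac{\mathrm dr}r\qquad(x>0).
\]
The function $\ell=x\phi'/\phi=\kappa+(q/2-\kappa)/(1+x)$ satisfies $\ell\ge\kappa$ and $x\ell'\ge\kappa-\ell$. Since $x^2\phi''/\phi=\ell^2-\ell+x\ell'$, it follows that
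\begin{equation}\label{convex}
x\phi'-\phi\ge(\kappa-1)\phi,\qquad x^2\phi''\ge(\kappa-1)\phi,\qquad 0\le\psi\le\phi .
\end{equation}
Also $x^k|\phi^{(k)}|+x^k|\psi^{(k)}|\lesssim\phi$ for $k\le2$. Finally, $\phi$ is increasing and $\phi(x)\le\min(x^{q/2},x^\kappa)$, so
\begin{equation}\label{phisize}
\phi(a)\lesssim a_1^{q/2}+a_2^\kappa+a_3^\kappa .
\end{equation}
The energy and its dissipation are
\[
\E(y,t)=\sqrt t\int\phi(a)\Big(K+\frac{|w|^2}{a^2}\Big)\dd\omega,\qquad
\D(y,t)=\sqrt t\int\phi(a)N\dd\omega .
\]

\begin{proposition}\label{energy}
There are $A\ge100$ and $K\ge1$, depending only on $q$, and a real function $\ZZ(y,t)$ such that
\begin{equation}\label{main}
\partial_t\E+\D\le\partial_y\ZZ,\qquad|\ZZ|+|\partial_y\E|\lesssim\sqrt{\E\D}.
\end{equation}
\end{proposition}

We prepare two lemmas. The first handles the derivatives in $y$.

\begin{lemma}\label{space}
We have $\big|\partial_y|w|^2\big|\lesssim a^2\sqrt N$. There are real functions $r_0,r_1$ with $|r_0|\le\frac32\sqrt{aV}$ and $|r_1|\lesssim a^2\sqrt N$ such that
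\[
\tfrac14a[\delta^2]=\partial_yr_0,\qquad \re\big(\overline w\,w[\Delta^2]\big)=|w[\Delta]|^2+\partial_yr_1+O(aV).
\]
\end{lemma}

\begin{proof}
Since $\partial_ya_j[P]=iv_ja_j[P\delta]$ and $\delta=Y-Y'$, we may take
\[
r_0=-\tfrac14\sum_jv_j^{-2}\partial_ya_j=-\tfrac i4\sum_jv_j^{-1}a_j[Y-Y'] .
\]
Next, $\partial_yw[P]=iw[PR]$ with $R=\Delta-\xi'$. With $P=\Delta+X$, this gives
\[
\partial_y|w|^2=-2\im\big(\overline w\,w[R]\big),\qquad
\partial_y\im\big(\overline w\,w[P]\big)=\re\big(\overline w\,w[PR]-\overline{w[R]}\,w[P]\big).
\]
The two right-hand sides, and $\im(\overline w\,w[P])$, do not change when real constants are added to $P$ or $R$. We may thus evaluate them with $P=\Delta+Y$ and $R=\Delta-Y'$. Lemma \ref{brackets} then gives the required bounds for $\partial_y|w|^2$ and for $r_1:=\frac s{s+1}\im(\overline w\,w[P])$. Because $Y-Y'=\Delta/s$, the second right-hand side equals
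\[
\tfrac{s+1}s\Big(\re\big(\overline w\,w[\Delta^2]\big)-|w[\Delta]|^2\Big)-\re\Big(\overline w\,w[YY']-\overline{w[Y']}\,w[Y]\Big),
\]
and the last term is $O(aV)$.
\end{proof}

The second lemma handles the derivatives in $\omega$ and $t$. We regard $\ba[P]=(a[P],w[P])$ as a vector in the real space $\R\times\C$, and write $n=m-c$.

\begin{lemma}\label{identity}
Let $\Theta$ be a smooth real function on $(0,\infty)\times\C$, with differential $\Theta'$ and Hessian $\Theta''$. Define $\Phi(\ba)=\Theta'(\ba)\ba$ and
\[
L_\Theta=\partial_t\Phi(\ba)+\frac{\Phi(\ba)}{2t}+\frac{\partial_\omega^2\Theta(\ba)}{4t^2}.
\]
Then, with all derivatives of $\Theta$ and $\Phi$ taken at $\ba$,
\begin{equation}\label{L}
\begin{aligned}
L_\Theta={}&\Theta''(\ba[n],\ba[n])-\Theta''(\ba,\ba[YY'])\\
&-(\Phi-\Theta)'\Big(\partial_yr_0,\frac{w[\Delta^2]}{4s^2}\Big)+\Phi'\big(A\partial_y^2a,-3w[\Delta^2]\big).
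\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Put $\mathbf h=(A\partial_y^2a,-3w[\Delta^2])$. From the definitions,
\[
\partial_\omega\ba=2t\,\ba[m],\qquad\partial_\omega^2\ba=4t^2\ba[m^2]-2t\,\ba,\qquad\partial_t\ba=-\ba[m^2]+\mathbf h .
\]
The chain rule and the relation $(\Phi-\Theta)'=\Theta''(\ba,\cdot)$ give
\[
L_\Theta=\Theta''(\ba[m],\ba[m])-\Theta''(\ba,\ba[m^2])+\Phi'\mathbf h .
\]
Since $\Theta''$ is symmetric, this is unchanged when $m$ is replaced by $n=m-c$. Now substitute $n^2=YY'+\frac14\delta^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{energy}]
We apply Lemma \ref{identity} twice. Below, $\phi$, $\psi$ and the $b_i$ are evaluated at $a$, and $a_y=\partial_ya$.

First take $\Theta_0=\psi(a)$, so that $\Phi_0=\phi(a)$. Put $b_0=a\psi''=\phi'-\phi/a$. As $a[n]=0$, \eqref{L} reads
\[
L_{\Theta_0}=-b_0(V+\partial_yr_0)+A\phi'\partial_y^2a=-b_0V-A\phi''a_y^2+b_0'a_yr_0+\partial_yZ_0,
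\]
where $Z_0=A\phi'a_y-b_0r_0$. By \eqref{convex}, the first two terms on the right add up to at most $-(\kappa-1)\phi\,(V/a+Aa_y^2/a^2)$. The third is at most $C_q\phi\sqrt{V/a}\,|a_y|/a$, with $C_q$ independent of $A$. We fix $A\ge100$ with $(\kappa-1)\sqrt A\ge C_q$, and conclude that
\begin{equation}\label{L0}
L_{\Theta_0}\le-\tfrac12(\kappa-1)\phi N_0+\partial_yZ_0 .
\end{equation}

Next take $\Theta_1=\psi(a)|w|^2/a^2$, so that $\Phi_1=\phi(a)|w|^2/a^2$. As $|w|\lesssim a$, we have $\Theta_1''=O(\phi/a^2)$. By Lemma \ref{brackets}, the first two terms of \eqref{L} are $O(\phi V/a)$. The other two add up to
\[
|w|^2\big(b_1\partial_y^2a-b_2\partial_yr_0\big)-b_3\re\big(\overline w\,w[\Delta^2]\big),
\]
where
\[
b_1=A\Big(\frac\phi{a^2}\Big)',\qquad b_2=\Big(\frac{\phi-\psi}{a^2}\Big)',\qquad b_3=\frac1{a^2}\Big(6\phi+\frac{\phi-\psi}{2s^2}\Big)\ge\frac{6\phi}{a^2}.
\]
Put $Z_1=|w|^2(b_1a_y-b_2r_0)-b_3r_1$. Lemma \ref{space} and the product rule give
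\[
L_{\Theta_1}=-b_3|w[\Delta]|^2+\partial_yZ_1-a_y\,\partial_y(b_1|w|^2)+r_0\,\partial_y(b_2|w|^2)+b_3'a_yr_1+O(\phi V/a).
\]
Here $a_y$ and $r_0$ are $O(a\sqrt{N_0})$, and the factors $\partial_y(b_1|w|^2)$, $\partial_y(b_2|w|^2)$ and $b_3'r_1$ are $O(\phi\sqrt N/a)$. Hence
\begin{equation}\label{L1}
L_{\Theta_1}\le-6\phi(N-N_0)+C\phi\sqrt{N_0N}+\partial_yZ_1\le-\phi N+C'\phi N_0+\partial_yZ_1 .
\end{equation}

Choose $K\ge1$ with $\frac12(\kappa-1)K\ge C'$, and set $Z=KZ_0+Z_1$. By \eqref{L0} and \eqref{L1},
\[
KL_{\Theta_0}+L_{\Theta_1}\le-\phi N+\partial_yZ .
\]
Multiply by $\sqrt t$ and integrate in $\omega$. The terms $\partial_\omega^2\Theta_i$ drop out, and we obtain the first half of \eqref{main} with $\ZZ=\sqrt t\int Z\dd\omega$. These operations are legitimate because $\phi/a^2$ is bounded (recall that $q\ge4$) and $V\le a[XX']$, so that every term decays rapidly. Finally, Lemma \ref{space} gives $|Z|+|\partial_y(K\Phi_0+\Phi_1)|\lesssim\phi\sqrt N$. The second half of \eqref{main} now follows from the Cauchy--Schwarz inequality.
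\end{proof}

\section{Proof of Theorem \ref{vector}}\label{vv}

We may assume that there are finitely many $\mu$ and that all $f^j_\mu$ are nonzero. We may also assume that $\widehat{f^j_\mu}\in C_c^\infty$. Indeed, multiply each function by $\varphi(\varepsilon x)$, where $\widehat\varphi\in C_c^\infty$ and $|\varphi|\le\varphi(0)=1$, and let $\varepsilon\to0$. We replace $f^3_\mu$ by its conjugate. Since increasing $q$ strengthens the theorem, we take $q\ge4$ and $q'<p_1$.

Let $\ff_1$ be the pointwise $\ell^q$ norm of $(f^1_\mu)$, and let $\ff_2,\ff_3$ be the pointwise $\ell^2$ norms of $(f^2_\mu)$, $(f^3_\mu)$. Normalize $\|\ff_j\|_{p_j}=1$. Put $\rho=\min(p_1/q',p_2/2,p_3/2)>1$ and
\[
U_0=(\ff_1^{p_1}+\ff_2^{p_2}+\ff_3^{p_3})^{1/\rho},\qquad U(y,t)=\gamma_{2At}*U_0(y).
\]
By Jensen's inequality,
\begin{equation}\label{jensen}
\langle\ff_1\rangle_{q'}\le U^{\rho/p_1},\qquad\langle\ff_j\rangle_2\le U^{\rho/p_j}\quad(j=2,3).
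\end{equation}
Since $\partial_tU=2A\partial_y^2U$, we have $\partial_t\int U^\rho\dd y=-2A\rho(\rho-1)\int U^{\rho-2}U_y^2\dd y$. Therefore
\begin{equation}\label{caloric}
\sup_{t>0}\int U^\rho\dd y+\int_0^\infty\!\!\int U^{\rho-2}U_y^2\dd y\dd t\lesssim\int U_0^\rho=3 .
\end{equation}

Let $\T_\mu$ be the density associated with $s_\mu$ and $(f^1_\mu,f^2_\mu,f^3_\mu)$. By \eqref{rep}, it suffices to prove that
\begin{equation}\label{goal}
\int_\varepsilon^{1/\varepsilon}\!\!\int\Big(\sum_\mu\sqrt t\int|\T_\mu|\dd\omega\Big)\dd y\dd t\lesssim1\qquad\text{uniformly in }0<\varepsilon<1 .
\end{equation}
For $\sigma\in2^\Z$ and integers $k\ge0$, consider the rescaled triples
\[
\big(2^{k/q}\sigma^{-\rho/p_1}f^1_\mu,\ \ 2^{k/2}\sigma^{-\rho/p_2}f^2_\mu,\ \ 2^{k/2}\sigma^{-\rho/p_3}f^3_\mu\big).
\]
We mark the associated quantities by the superscripts $k,\sigma$. Let $\E^{k,\sigma}$, $\D^{k,\sigma}$ and $\ZZ^{k,\sigma}$ be the sums over $\mu$ of the functions in Proposition \ref{energy}. By the Cauchy--Schwarz inequality, these sums again satisfy \eqref{main}.

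Minkowski's inequality gives $\sum_\mu\langle f^1_\mu\rangle_{q'}^q\le\langle\ff_1\rangle_{q'}^q$. Also $\sum_\mu\langle f^j_\mu\rangle_2^{2\kappa}\le\langle\ff_j\rangle_2^{2\kappa}$ for $j=2,3$. Combining these with Lemma \ref{size}, \eqref{phisize} and \eqref{jensen}, we see that on the set $R_\sigma=\{(y,t):\sigma/2\le U\le4\sigma\}$,
\begin{equation}\label{local}
\sup_\omega a_\mu^{k,\sigma}\lesssim2^k,\qquad\E^{k,\sigma}\lesssim2^{k\kappa}.
\end{equation}

We now dominate $\T_\mu$ by the dissipation. Fix $\mu$ and $(y,\omega,t)$, and choose $\sigma$ with $\sigma\le U(y,t)<2\sigma$. As $k$ increases, $a^{k,\sigma}_\mu$ starts from a value $O(1)$, at most doubles at each step, and tends to infinity. So $a^{k,\sigma}_\mu\approx1$ for some $k\ge0$. For this $k$, \eqref{mean} and \eqref{local} give $t(c^{k,\sigma}_\mu)^2\lesssim1+k$. By trilinearity and \eqref{pointwise},
\[
|\T_\mu|=\sigma^\rho2^{-k(1+1/q)}|\T_\mu^{k,\sigma}|\lesssim\sigma^\rho(1+k)2^{-k(1+1/q)}\phi(a_\mu^{k,\sigma})N_\mu^{k,\sigma}.
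\]
Let $\chi\ge0$ be smooth, supported in $(\frac12,4)$ and equal to $1$ on $[1,2]$. With $\chi_\sigma=\chi(U/\sigma)$, we have shown that
\begin{equation}\label{dominate}
\sum_\mu\sqrt t\int|\T_\mu|\dd\omega\lesssim\sum_{k\ge0}(1+k)2^{-k(1+1/q)}\sum_\sigma\sigma^\rho\chi_\sigma^2\,\D^{k,\sigma}.
\end{equation}

It remains to integrate the dissipation. We drop the superscripts, and take all double integrals over $y\in\R$ and $\varepsilon<t<1/\varepsilon$. Multiplying \eqref{main} by $\chi_\sigma^2$ and integrating by parts gives
\[
\iint\chi_\sigma^2\D\le\int(\chi_\sigma^2\E)(y,\varepsilon)\dd y+\iint\big(\E\,\partial_t\chi_\sigma^2-\ZZ\,\partial_y\chi_\sigma^2\big).
\]
The heat equation for $U$ shows that $\partial_t\chi_\sigma^2=2A\partial_y^2\chi_\sigma^2+O(\sigma^{-2}U_y^2\mathbf 1_{R_\sigma})$. We move one derivative in $y$ onto $\E$ and use the second half of \eqref{main}. The last double integral is then bounded by a multiple of
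\[
\iint_{R_\sigma}\Big(\chi_\sigma\sqrt{\E\D}\,\frac{|U_y|}\sigma+\E\,\frac{U_y^2}{\sigma^2}\Big).
\]
As $\iint\chi_\sigma^2\D$ is finite, we may absorb the factor $\chi_\sigma\sqrt\D$ into the left-hand side. With \eqref{local}, this yields
\[
\iint\chi_\sigma^2\D^{k,\sigma}\lesssim2^{k\kappa}\Big(\big|\{y:U(y,\varepsilon)\ge\sigma/2\}\big|+\sigma^{-2}\iint_{R_\sigma}U_y^2\Big).
\]
Multiply by $\sigma^\rho$ and sum over $\sigma\in2^\Z$. By \eqref{caloric}, the result is $O(2^{k\kappa})$. In view of \eqref{dominate}, the left-hand side of \eqref{goal} is at most a multiple of
\[
\sum_{k\ge0}(1+k)2^{-k(1+1/q)}2^{k\kappa}=\sum_{k\ge0}(1+k)2^{-k/(2q)}<\infty .
\]
This proves Theorem \ref{vector}.\qed

\section{Proof of Theorem \ref{sums}}

The convolution kernel of $\varphi^i_\mu$ is $O\big(|I^i_\mu|(1+|I^i_\mu||x|)^{-2}\big)$. Hence
\[
|f^i_\mu|\lesssim\mathcal Mf^i\qquad\text{and}\qquad|f^i_\mu|\lesssim\mathcal M(S_{I^i_\mu}f^i).
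\]
By the second bound, (FS) and (RF), the linear map $f^i\mapsto(f^i_\mu)$ is bounded from $L^p$ to $L^p(\ell^2)$ for $2\le p<\infty$. By the first, it is bounded from $L^r$ to $L^r(\ell^\infty)$ for $r>1$. If $p_1<2$, interpolation between $p=2$ and some $r\in(1,p_1)$ shows that it is bounded from $L^{p_1}$ to $L^{p_1}(\ell^q)$ for some finite $q$. Modulations do not affect these norms, so Theorem \ref{vector} gives the result.\qed

\section{Proof of Theorem \ref{polygon}}

The square $[-1,1]^2$ gives the bounded operator $S_{[-1,1]}f\cdot S_{[-1,1]}g$. It is therefore enough to treat the complement of $P_{\mathrm{lac}}$ in this square, one quadrant at a time. We write the argument for the first quadrant. In the others the intervals below are reflected, the sign of the slope may change, and the same estimates apply.

For $\mu\ge1$ let $\xi_\mu=\cos\pi2^{-\mu}$ and $\eta_\mu=\sin\pi2^{-\mu}$, and put
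\[
I_\mu=[\xi_\mu,\xi_{\mu+1}],\quad L_\mu=[\xi_{\mu+1},1],\quad J_\mu=[\eta_{\mu+1},\eta_\mu],\quad K_\mu=-(I_\mu\cup L_\mu)-J_\mu .
\]
Up to a null set, $D=[0,1]^2\setminus P_{\mathrm{lac}}$ is the disjoint union of the rectangles $L_\mu\times J_\mu$ and of the triangles cut from $I_\mu\times J_\mu$ by the edges of the polygon. The $\mu$-th edge passes through $(\xi_\mu,\eta_\mu)$, and its slope $s_\mu$ satisfies $|s_\mu|=\cot(3\pi2^{-\mu-2})$. Thus $|s_1|=\sqrt2-1$, and $|s_\mu|>1.49$ for $\mu\ge2$. In every quadrant, then, $s_\mu\in\Sigma$.

For Schwartz functions $f,g,h$, set $f_\mu=S_{I_\mu}f$, $g_\mu=S_{J_\mu}g$ and $h_\mu=S_{K_\mu}h$. The characteristic function of the $\mu$-th triangle is
\[
\tfrac12\chi_{I_\mu\times J_\mu}(\xi,\eta)\Big(1\pm\sgn\big(s_\mu(\xi-\xi_\mu)-(\eta-\eta_\mu)\big)\Big).
\]
Consequently,
\begin{equation}\label{split}
\begin{aligned}
\Big|\int T_D(f,g)\,h\Big|\le{}&\sum_\mu\Big|\int H_{s_\mu}\big(M_{\xi_\mu}f_\mu,M_{\eta_\mu}g_\mu\big)\,M_{-\xi_\mu-\eta_\mu}h_\mu\Big|\\
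&+\int\sup_\mu\big(|f_\mu|+|S_{L_\mu}f|\big)\sum_\mu|g_\mu h_\mu| .
\end{aligned}
\end{equation}

We have $1-\xi_\mu\approx4^{-\mu}$ and $\eta_\mu\approx2^{-\mu}$. So for large $\mu$ the points of $I_\mu$ have distance $\approx4^{-\mu}$ from $1$, while those of $J_\mu$ and $K_\mu$ have distance $\approx2^{-\mu}$ from $0$ and $-1$, respectively. By (LP), the square functions of $(f_\mu)$, $(g_\mu)$ and $(h_\mu)$ are bounded in $L^{p_1}$, $L^{p_2}$ and $L^{p_3}$ by the norms of $f$, $g$ and $h$. Theorem \ref{vector} with $q=2$ now bounds the first term of \eqref{split} by a multiple of $\|f\|_{p_1}\|g\|_{p_2}\|h\|_{p_3}$.

H\"older's inequality does the same for the second term, once we know that
\[
\big\|\sup_\mu|S_{L_\mu}f|\big\|_{p_1}\lesssim\|f\|_{p_1}.
\]
To see this, take a smooth $\varphi$ supported in $[-3,3]$ and equal to $1$ on $[-2,2]$, and let $L_\mu'=[1-3\cdot4^{-\mu},\xi_{\mu+1}]$. Since $|L_\mu|\le2\cdot4^{-\mu}$, we have almost everywhere
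\[
\chi_{L_\mu}(\xi)=\varphi\big(4^\mu(\xi-1)\big)\big(\chi_{(-\infty,1]}(\xi)-\chi_{L'_\mu}(\xi)\big).
\]
It follows that
\[
\sup_\mu|S_{L_\mu}f|\lesssim\mathcal M\Big(|S_{(-\infty,1]}f|+\Big(\sum_\mu|S_{L'_\mu}f|^2\Big)^{1/2}\Big),
\]
and (LP) applies to the intervals $L'_\mu$. Theorem \ref{polygon} follows by duality.\qed

\end{document}
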